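\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{eg}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fr}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\n}{\mathfrak n}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Lattice actions with one hyperbolic element]{Global rigidity of higher rank lattice actions\\ with one Anosov, partially hyperbolic or dominated element}
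\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a higher rank lattice act smoothly on a closed manifold, preserving a probability measure of full support. The measure may be singular. We prove that if one element is Anosov, then the action is smoothly conjugate to an affine action on an infranilmanifold. For lattices in absolutely simple groups we obtain a smooth affine model in two more cases. In the first, one element has a dominated splitting and the superrigidity representation is irreducible. In the second, the measure is a volume and one element is partially hyperbolic, with a stable bundle whose translates span the tangent bundle. Nothing is assumed about the dimension or the topology of the manifold. The main tool is an elliptic regularity lemma for H\"older distributions that satisfy pointwise relations.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
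\tableofcontents

\section{Introduction}

This paper classifies actions of higher rank lattices in which a single element has some uniform hyperbolicity. The manifold $M$ is always closed, connected and of positive dimension, and smooth means $C^\infty$. For $\SL(n,\R)$ the result reads as follows.

\begin{coro}\label{intro:coro}
Let $\Gamma$ be a lattice in $\SL(n,\R)$, $n\ge3$. Let $\alpha\colon\Gamma\to\Diff^\infty(M)$ preserve a Borel probability measure $\mu$ of full support, and let $\gamma_0\in\Gamma$.
\begin{enumerate}
\item If $\alpha(\gamma_0)$ is Anosov, then $\alpha$ is smoothly conjugate to an affine action on an infranilmanifold.
\item If $\dim M=n$ and $\alpha(\gamma_0)$ has a dominated splitting, then $\alpha$ is smoothly conjugate to an affine action on $\mathbb T^n$.
\item If $\mu$ is a smooth volume, $\alpha(\gamma_0)$ is partially hyperbolic, and the $\Gamma$-translates of its stable bundle span $TM$, then $\alpha$ is smoothly conjugate to an affine action on a double coset manifold $\Lambda\backslash H/K$ with $K$ compact.
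\end{enumerate}
\end{coro}

In (1) and (2) the measure can even be atomic, so a dense set of finite orbits is enough. An invariant volume is then part of the conclusion.

Two theorems motivate this work.
\begin{enumerate}
\item Lee \cite{Lee} considered volume preserving $C^1$ actions of lattices in $\SL(n,\R)$, $\mathrm{Sp}(2n,\R)$ and $\mathrm{SO}(n,n)$ in the dimension of the defining representation. He showed that one dominated splitting forces the manifold to be a torus or an infra-torus. He also obtained an affine model, under a lifting hypothesis for the last two families.
\item Lee and Maldonado \cite{LM} recently proved that a volume preserving action of a lattice in a higher rank simple Lie group with one Anosov element is affine on an infranilmanifold, in any dimension. They ask whether every such Anosov action has to preserve a volume.
\end{enumerate}
For smooth actions we replace the volume in both theorems by an arbitrary invariant measure of full support. In the volume preserving case we replace the Anosov element by a partially hyperbolic one, with no condition on the dimension or the dynamics of its center.

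We mention some other related results. When the manifold is already known to be a torus or a nilmanifold, Anosov actions were treated by Katok, Lewis and Zimmer \cite{KLZ}, by Margulis and Qian \cite{MQ}, and by Brown, Rodriguez Hertz and Wang \cite{BRHW}. Certain partially hyperbolic actions on such manifolds were treated by Lee and Sandfeldt \cite{LS}. The spanning condition in (3) is the weak hyperbolicity of \cite{MQ}, imposed on the conjugates of one element.

On general manifolds, Feres and Labourie \cite{FL} and Goetze and Spatzier \cite{GS} obtained classifications under stronger hyperbolicity assumptions. Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} classified volume preserving accessible actions of the connected group, assuming that a dense set of elements of a split Cartan subgroup is partially hyperbolic. Brown and Lee \cite{BrL} need no invariant measure for Anosov actions of lattices in $\SL(n,\R)$ in dimension $n\ge4$. For real analytic actions, Rodriguez Hertz and Wang classified all actions of these lattices in dimension $n$ \cite{RHW1}. In any dimension, given an ergodic invariant volume, they found a homogeneous model on an open dense set \cite{RHW2}.

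\subsection{Statement of the main theorem}

\begin{nota}\label{nota}
$G$ is the group of real points of a simply connected semisimple algebraic $\R$-group, all of whose simple factors have real rank at least $2$. Its Lie algebra is $\g$, and $\Gamma<G$ is a lattice. We call $G$ \emph{absolutely simple} if $\g\otimes\C$ is simple. We write $d(G)$ for the least dimension of a nontrivial real representation of $G$.
\end{nota}

Let $f$ be a diffeomorphism of $M$. A continuous invariant splitting $TM=E\oplus F$ into nonzero bundles is \emph{dominated} if there are $C,\lambda>0$ with
\[\|D_xf^n|_E\|\,\|(D_xf^n|_F)^{-1}\|\le Ce^{-\lambda n}\qquad(x\in M,\ n\ge0).\]
We say that $E$ is \emph{contracted} if $\lim_n\frac1n\log\sup_x\|D_xf^n|_E\|<0$, and \emph{non-expanded} if this limit is at most $0$. Given an action $\alpha$, the \emph{translates} of $E$ are the bundles $\gamma E=D\alpha(\gamma)E$.

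A \emph{double coset manifold} is a quotient $\Lambda\backslash H/K$, where $H$ is a Lie group, $K$ is a compact subgroup, and $\Lambda$ is a cocompact lattice acting freely on $H/K$. A diffeomorphism of it is \emph{affine} if it is induced by $hK\mapsto b\,\Phi(h)K$, with $b\in H$ and $\Phi$ an automorphism of $H$ preserving $K$. Infranilmanifolds are the case $H=N\rtimes K$ with $N$ simply connected nilpotent and $K$ finite.

Cocycle superrigidity attaches finitely many representations of $G$ on $\R^{\dim M}$ to an action with an invariant probability measure (Theorem \ref{thm:CSR}). We call them its \emph{superrigidity representations}.

\begin{theorem}[Main theorem]\label{thm:main}
Let $G$ and $\Gamma$ be as in Notation \ref{nota}. Let $\alpha\colon\Gamma\to\Diff^\infty(M)$ preserve a Borel probability measure $\mu$ of full support, and let $TM=E\oplus F$ be a dominated splitting for some $\alpha(\gamma_0)$. Assume one of the following.
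\begin{enumerate}
\item[\textbf{A}.] $\alpha(\gamma_0)$ is Anosov, with stable bundle $E$ and unstable bundle $F$.
\item[\textbf{I}.] $G$ is absolutely simple and some superrigidity representation is irreducible. The second condition is automatic if $\dim M=d(G)$.
\item[\textbf{P}.] $G$ is absolutely simple, $\mu$ is a smooth volume, $E$ is contracted, and the translates of $E$ span $TM$.
\end{enumerate}
Then $\alpha$ preserves a smooth affine connection and a smooth volume, and it is smoothly conjugate to an affine action on a double coset manifold.

In case \textbf{A} this manifold is an infranilmanifold. In case \textbf{I} it is a flat torus, provided the representation is absolutely irreducible and is not the adjoint representation.
\end{theorem}

\begin{eg}
Case \textbf{P} includes actions with no Anosov element. One is the adjoint action of $\SL(n,\mathbb Z)$ on $\mathbb T^{n^2-1}$. Others are the actions by translations on compact quotients $H/\Lambda$, where $G<H$ fixes no nonzero vector in the Lie algebra of $H$.
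\end{eg}

\begin{eg}
The invariant measure cannot be omitted in case \textbf{I}. Let $\Gamma<\SL(n,\R)$ act linearly on the Hopf manifold $(\R^n\setminus\{0\})/(v\sim2v)$. Every element having eigenvalues of different moduli has a dominated splitting, but there is no invariant probability measure.

The spanning condition cannot be omitted in case \textbf{P}. Take the product of a volume preserving Katok--Lewis action \cite{KL} with the toral action defined by $\mathrm{Sym}^k\mathbb Z^n$. If $\gamma_0$ is hyperbolic and $k$ is large, the most contracted directions of the torus form the contracted bundle of a dominated splitting. An invariant connection on the product would induce one on the first factor, and there is none \cite{BF}.
\end{eg}

\subsection{The minimal dimension}

In the dimensions of \cite{Lee} we obtain the following. There is no volume or lifting hypothesis, and no infra-torus other than the torus occurs.

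\begin{coro}\label{coro:main}
Let $(G,\dim M)$ be $(\SL(n,\R),n)$ with $n\ge3$, $(\mathrm{Sp}(2n,\R),2n)$ with $n\ge2$, or $(\mathrm{Spin}(n,n),2n)$ with $n\ge4$. Suppose that a smooth action of $\Gamma$ on $M$ preserves a probability measure of full support and that one element has a dominated splitting. Then the action is smoothly conjugate to an affine action on a torus.
\end{coro}

\begin{rmk}
We need $C^\infty$ actions, whereas \cite{Lee} also gives topological conclusions for $C^1$ actions, and \cite{LM} allows $C^{2+\epsilon}$ actions and nonlinear covering groups. We answer the question of Lee and Maldonado only when some invariant measure has full support. Whether an Anosov action always has such a measure is not decided here.
\end{rmk}

\subsection{Organization of the paper}
Section \ref{sec:pre} lists the theorems we quote. Section \ref{sec:aux} contains three lemmas that do not involve the action, among them the regularity lemma. Section \ref{sec:main} constructs the invariant connection, and Section \ref{sec:rig} derives the affine models.

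The comparison of the superrigidity frame with the translates of a continuous splitting goes back to \cite{KLZ} and \cite{Lee}. The use of the algebra generated by the projections is due, in the Anosov case, to \cite{LM}. The new step is Proposition \ref{prop:smooth}. It shows that the algebraic relations among the translates of a non-expanded bundle force that bundle to be smooth. No absolute continuity enters this step, which is why singular measures and center directions can be handled.

\section{Preliminaries}\label{sec:pre}

\subsection{Settings}
We put $d=\dim M$ and $V=\R^d$, and we fix a Riemannian metric on $M$. A frame at $x$ is a linear isomorphism $V\to T_xM$. We write $\gamma x$ for $\alpha(\gamma)(x)$ and $D_x\gamma$ for $D_x\alpha(\gamma)$.

The group $G$ is connected. Its finite dimensional representations are algebraic, completely reducible and of determinant one. By the Borel density theorem, a $\Gamma$-invariant subspace of such a representation is $G$-invariant. By the same theorem, any finitely many nonempty Zariski open subsets of $G$ have a common point in $\Gamma$.

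The bundles of a dominated splitting of a smooth diffeomorphism are H\"older continuous; see \cite{HPS,CP}.

\subsection{Cocycle superrigidity}
We use Zimmer's theorem in the form of \cite[Theorem 1.4]{FM}, extended to nonergodic measures in \cite[Theorem 4.5]{FMW}. As $G$ has finitely many representations on $V$ up to conjugacy, it can be stated as follows.

\begin{theorem}\label{thm:CSR}
Let $\Gamma$ act on $M$ by $C^1$ diffeomorphisms preserving a probability measure $\mu$. There are a partition mod $0$ of $M$ into invariant sets $M_1,\dots,M_l$ of positive measure, representations $\pi_i\colon G\to\GL(V)$, compact groups $\KK_i<\GL(V)$ centralizing $\pi_i(G)$, and a measurable field of frames $\sigma$ such that
\begin{equation}\label{eq:CSR}
D_x\gamma\,\sigma(x)=\sigma(\gamma x)\,\pi_i(\gamma)\,\kappa(\gamma,x),\qquad\kappa(\gamma,x)\in\KK_i,
\end{equation}
for all $\gamma\in\Gamma$ and almost all $x\in M_i$.
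\end{theorem}

\subsection{Three theorems on affine connections}

\begin{theorem}[Benoist--Labourie \cite{BL}]\label{thm:BL}
Let $f$ be a smooth topologically transitive Anosov diffeomorphism of $M$ whose stable and unstable bundles are smooth. If $f$ preserves a smooth affine connection, then $f$ is smoothly conjugate to an affine diffeomorphism of an infranilmanifold.
\end{theorem}

\begin{theorem}[Fried \cite{Fried}]\label{thm:Fried}
Let $M$ carry a flat torsion free connection whose holonomy consists of similarities. Then either there is a parallel Riemannian metric, or the developing map is a covering of the complement of a point in $\R^d$.
\end{theorem}

\begin{theorem}[{\cite[Chapter VI, \S7]{KN}}]\label{thm:KN}
Consider a complete affine connection with parallel torsion and parallel curvature on a simply connected manifold. Then parallel transport along any path is the differential of a global affine transformation.
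\end{theorem}

\section{Auxiliary lemmas}\label{sec:aux}

\subsection{Algebras normalized by $G$}
Let $\pi\colon G\to\GL(V)$ be a representation. We call an idempotent $p\in\End(V)$ \emph{essential} if it preserves every $G$-submodule and its restriction to each irreducible submodule is neither $0$ nor $I$. In that case the subspaces $\pi(g)pV$ span $V$, the idempotent $I-p$ is essential too, and $V^G=0$. Part (2) below is a variant of \cite[Lemma 2.5]{Feres}.

\begin{lem}\label{lem:alg}
Let $A\subset\End(V)$ be a unital subalgebra that is normalized by $\pi(G)$ and preserves every $G$-submodule. Let $\z$ be its commutant and $Z=\z^\times$.
\begin{enumerate}
\item $A$ is semisimple and $\pi(G)\subset A^\times Z$.
\item If $G$ is absolutely simple and $V$ is irreducible, then $A$ contains $\pi(G)$ or commutes with it.
\item If $G$ is absolutely simple and $A$ contains an essential idempotent, then $\pi(G)\subset A$.
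\item If $A$ contains an essential idempotent, then every symmetric bilinear map $B\colon V\times V\to V$ with $B(v,\cdot)\in\z$ for all $v$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The radical $J$ of $A$ is nilpotent and normalized by $\pi(G)$. If $W$ is an irreducible submodule, then $JW$ is a proper submodule of $W$, so $JW=0$. Hence $J=0$.

Every derivation of $A$ is therefore $\ad a$ for a unique $a\in[A,A]$. Applying this to $\ad\pi(X)$ for $X\in\g$, we write $\pi(X)=\pi'(X)+\pi''(X)$ with $\pi'(X)\in[A,A]$ and $\pi''(X)\in\z$. By uniqueness, $\pi'$ and $\pi''$ are commuting representations of $\g$. Exponentiating gives $\pi(G)\subset A^\times Z$.

(2) We show that $\pi'=0$ or $\pi''=0$. The Casimir operators of $\pi$, $\pi'$ and $\pi''$ commute with $\pi(\g)$ and have real eigenvalues, so they are scalars. Hence $\Omega=\sum_k\pi'(X_k)\pi''(X^k)$ is a scalar, where $(X_k)$ and $(X^k)$ are dual bases for the Killing form.

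Suppose that $\pi'$ and $\pi''$ are both nonzero. Their Casimir scalars are then positive. So in an irreducible $(\g\oplus\g)$-summand $U'\otimes U''$ of $V\otimes\C$ both factors are nontrivial, hence faithful for $\g\otimes\C$. On this summand $\Omega$ is nonzero and has trace zero, which is impossible for a scalar.

(3) Let $W$ be an irreducible submodule. An idempotent of $W$ other than $0$ and $I$ cannot commute with $G$. By (2), $A|_W$ contains $\pi(\g)|_W$. Then $\pi''(\g)|_W$ lies in the center of $A|_W$, and so vanishes because $\g$ is perfect. Thus $\pi''=0$.

(4) For $a,a'\in A$, symmetry gives $aa'B(v,w)=B(av,a'w)=a'aB(v,w)$. So $B$ takes values in the subspace $V_0$ annihilated by the ideal generated by $[A,A]$. This subspace is a $G$-submodule. The commutative algebra $A|_{V_0}$ has finitely many idempotents, so the connected group $G$ commutes with each of them. As one of them is the restriction of an essential idempotent, $V_0=0$.
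\end{proof}

\subsection{Approximate integral manifolds}
The next lemma is a finite order version of the plaque families of \cite{HPS}.

\begin{lem}\label{lem:plaque}
Let $TM=E\oplus F$ be dominated for a smooth diffeomorphism $f$, with $E$ non-expanded, and let $k\ge1$. There are maps $c_x$, $x\in M$, from a ball of fixed radius in $E_x$ to $M$, with derivatives of each order bounded uniformly in $x$, such that $c_x(0)=x$, $D_0c_x$ is the inclusion, and
\[\operatorname{dist}\big(E_{c_x(v)},\ \im D_vc_x\big)\le C|v|^k.\]
\end{lem}

\begin{proof}
Let $\beta\le1$ be a H\"older exponent of $E$, and take an integer $m\ge k/\beta$. Put
\[L=\max\{1,\sup_x\|D_xf|_E\|\},\qquad\eta=\sup_x\|D_xf|_E\|\,\|(D_xf|_F)^{-1}\|.\]
For the powers of $f$, the first quantity grows subexponentially and the second decays exponentially. After replacing $f$ by a power, we may assume $2\eta(2L)^m<1$.

Write $\exp_{fx}^{-1}\circ f\circ\exp_x=(f_x^E,f_x^F)$ near $0\in E_x\oplus F_x$. We look for polynomial maps $\varphi_x=\sum_{j=2}^m\varphi_x^j\colon E_x\to F_x$, continuous in $x$, with $\varphi^j_x$ homogeneous of degree $j$, such that
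\begin{equation}\label{eq:formal}
f_x^F(v,\varphi_xv)=\varphi_{fx}(v')+O(|v|^{m+1}),\qquad v'=f_x^E(v,\varphi_xv).
\end{equation}
In degree $j$ this prescribes
\[\varphi^j_x-(D_xf|_F)^{-1}\circ\varphi^j_{fx}\circ D_xf|_E\]
in terms of the lower degrees. The operator applied to $\varphi^j$ in the second term has norm at most $\eta L^{j-1}<1$. So the equations can be solved successively. Put $c_x(v)=\exp_x(v+\varphi_xv)$.

In the chart $\exp_x$, the plane $E_{c_x(v)}$ is the graph of a linear map $S_x(v)\colon E_x\to F_x$. Let $\omega(t)$ be the supremum of $\|S_x(v)-D_v\varphi_x\|$ over $x\in M$ and $|v|\le t$. By \eqref{eq:formal} and its derivative, $Df$ carries the graph of $D_v\varphi_x$ to within $O(|v|^m)$ of the graph of $D_{v'}\varphi_{fx}$. By invariance and H\"older continuity of $E$, it carries the graph of $S_x(v)$ to within $O(|v|^{m\beta})$ of the graph of $S_{fx}(v')$.

For small $v$ we have $|v'|\le2L|v|$, and $Df^{-1}$ acts on graphs of small slope with Lipschitz constant at most $2\eta$. Therefore
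\[\omega(t)\le2\eta\,\omega(2Lt)+Ct^{m\beta}\]
for small $t$. Since $2\eta(2L)^{m\beta}<1$, iteration gives $\omega(t)=O(t^{m\beta})$.
\end{proof}

\subsection{A regularity lemma}
Journ\'e's lemma \cite{J} and its Fourier analytic versions \cite{HK,RT,FKS} concern one function that is smooth along several foliations. In our situation there are several functions, each smooth only along its own distribution, and they are coupled by a pointwise constraint. Condition (b) below says that the resulting system is elliptic.

\begin{lem}\label{lem:ell}
Fix decompositions $\R^d=U_j\oplus U_j'$ for $1\le j\le m$, and a smooth embedded submanifold $Y$ of $\prod_j\Hom(U_j,U_j')$. Let $u=(u_1,\dots,u_m)$ be a H\"older map from an open subset of $\R^d$ to $Y$, and let $E_j(x)$ be the graph of $u_j(x)$. Assume the following.
\begin{enumerate}
\item[(a)] For every $k$ there is a constant $C$, locally uniform in $x$, with this property. For each $j$ and each $v\in E_j(x)$ with $|v|\le1$, there are curves $c$ and $w$ defined for $|t|\le1/C$, of $C^k$ norm at most $C$, such that
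\[c(0)=x,\qquad c'(0)=v,\qquad|u_j(c(t))-w(t)|\le C|t|^k.\]
\item[(b)] For every $x$, every covector $\xi\neq0$ and every nonzero $y\in T_{u(x)}Y$, there is $j$ with $\xi|_{E_j(x)}\neq0$ and $y_j\ne0$.
\end{enumerate}
Then $u$ is smooth.
\end{lem}

\begin{proof}
Suppose that $u$ is locally $C^s$, with $s>0$ not an integer, and put $\beta=\min(s,1)$. We show that $u$ is locally $C^{s'}$ for every $s'<s+\beta^2$. Iterating this proves the lemma.

We work on a small ball $\mathcal O$. After multiplying by a cutoff equal to $1$ near $\overline{\mathcal O}$, we regard $u$ as a compactly supported $C^s$ function on $\R^d$. Fix an integer $k\ge s+2$, and let $\Delta^k_h$ be the $k$-th finite difference with step $h$. Write $u=T_x+\rho_x$, where $T_x$ is the Taylor polynomial of degree $\lfloor s\rfloor$ at $x$. If $z,z'$ are within distance $O(r)$ of $x$, then
\begin{equation}\label{eq:rem}
|\rho_x(z)|\le Cr^s,\qquad|\rho_x(z)-\rho_x(z')|\le Cr^{s-\beta}|z-z'|^\beta.
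\end{equation}
Since $\Delta_h^kT_x=0$, it follows that for all $x\in\R^d$ and $|h|,|h'|\le r$,
\begin{equation}\label{eq:diff}
|\Delta_h^ku(x)|\le Cr^s,\qquad|\Delta^k_hu(x)-\Delta^k_{h'}u(x)|\le Cr^{s-\beta}|h-h'|^\beta.
\end{equation}

\emph{Step 1: some differences are smaller.} Let $x\in\mathcal O$, let $r$ be small, and take $v$ and $c$ as in (a). The $k$-th differences at $t=0$, with step $r$, of $u_j\circ c$ and of $T_x\circ c$ are $O(r^k)$. So the same holds for the $j$-th component of $\rho_x\circ c$. Since $c(ir)=x+irv+O(r^2)$ for $0\le i\le k$, \eqref{eq:rem} gives
\begin{equation}\label{eq:along}
|\Delta^k_{rv}u_j(x)|\le Cr^{s+\beta}\qquad(v\in E_j(x),\ |v|\le1).
\end{equation}
Next, write $Y$ locally as the zero set of a submersion $\Psi$. Then
\[0=\Psi(u(z))=\Psi(T_x(z))+D_{u(x)}\Psi\,\rho_x(z)+O(|z-x|^{s+\beta}).\]
The function $\Psi\circ T_x$ has bounded derivatives near $x$. Taking differences gives
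\begin{equation}\label{eq:normal}
|D_{u(x)}\Psi\,\Delta^k_{rv}u(x)|\le Cr^{s+\beta}\qquad(v\in\R^d,\ |v|\le1).
\end{equation}

\emph{Step 2: freezing the coefficients.} Let $v$ run through a $C^\beta$ basis of $E_j$ in \eqref{eq:along}, and through the standard basis in \eqref{eq:normal}. We obtain finitely many pairs $(L_i(x),v_i(x))$, each consisting of a linear map and a vector of norm at most $1$, both $C^\beta$ in $x$, such that
\[|L_i(x)\Delta^k_{rv_i(x)}u(x)|\le Cr^{s+\beta}.\]
By (b), for each $\xi\ne0$ the maps $L_i(x)$ with $\xi(v_i(x))\ne0$ have no common nonzero kernel vector.

Let $x_0$ lie in a smaller concentric ball $\mathcal O'$, and put $L_i=L_i(x_0)$, $v_i=v_i(x_0)$. By \eqref{eq:diff},
\begin{equation}\label{eq:frozen}
|L_i\Delta^k_{rv_i}u(x)|\le Cr^s\big(r^\beta+|x-x_0|^{\beta^2}\big)\qquad\text{for all }x\in\R^d.
\end{equation}
For $x\notin\mathcal O$ this uses only the first bound in \eqref{eq:diff}.

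\emph{Step 3: inverting the symbol.} Let $\psi$ be a Schwartz function with $\hat\psi$ supported in $\{\frac12\le|\xi|\le2\}$, and let $\psi_r(z)=r^{-d}\psi(z/r)$. The symbol of $\Delta^k_{v_i}$ is $m_i(\xi)=(e^{\sqrt{-1}\,\xi(v_i)}-1)^k$. On the annulus it vanishes only where $\xi(v_i)=0$. So the matrix $S(\xi)=\sum_i|m_i(\xi)|^2L_i^*L_i$ is positive definite there, uniformly for $x_0\in\mathcal O'$.

Define matrix valued functions $B_i$ by $\hat B_i=\hat\psi\,\overline{m_i}\,S^{-1}L_i^*$. They stay in a bounded subset of the Schwartz space, and $\sum_i\hat B_im_iL_i=\hat\psi I$. Hence
\[\psi_r*u=\sum_i(B_i)_r*\big(L_i\Delta^k_{rv_i}u\big).\]
Evaluating at $x_0$ and using \eqref{eq:frozen} gives $|\psi_r*u(x_0)|\le Cr^{s+\beta^2}$.

The same argument applies to the derivatives of $\psi$. Thus the derivatives of order $a$ of $\psi_r*u$ are $O(r^{s+\beta^2-a})$ on $\mathcal O'$. For a Littlewood--Paley function $\psi$, the map $u$ differs from $\sum_{n\ge n_0}\psi_{2^{-n}}*u$ by a smooth function. By these bounds the series converges in $C^{s'}(\mathcal O')$ for every $s'<s+\beta^2$.
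\end{proof}

\section{Proof of the main theorem: the invariant connection}\label{sec:main}

We keep the assumptions of Theorem \ref{thm:main} and write $f=\alpha(\gamma_0)$. In Section \ref{sec:cont} we extract from the splitting a continuous subbundle $\Fr$ of the frame bundle. In Section \ref{sec:smooth} we prove that non-expanded bundles are smooth. In Section \ref{sec:cases} we deduce, separately in each case, that $\Fr$ is smooth. The connection is constructed in Section \ref{sec:conn}.

\subsection{A continuous bundle of frames}\label{sec:cont}
The group $\Gamma$ acts on the algebra of continuous sections of $\End(TM)$ by
\[(\gamma\cdot S)(\gamma x)=D_x\gamma\,S(x)\,(D_x\gamma)^{-1}.\]
Let $P$ be the projection onto $E$ along $F$, and let $\mathcal A$ be the unital algebra generated by $\Gamma\cdot P$. Take $\sigma$ and $\pi_i$ from Theorem \ref{thm:CSR}, and put $\pi=\pi_1$. In case \textbf{I}, number the representations so that $\pi$ is irreducible.

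\begin{prop}\label{prop:cont}
After multiplying $\sigma$ by a constant matrix on each $M_i$, and conjugating $\pi_i$ accordingly, there are a subalgebra $A\subset\End(V)$ and an isomorphism $\theta\colon A\to\mathcal A$ with the following properties.
\begin{enumerate}
\item For each $i$, the algebra $A$ lies in the linear span of $\pi_i(G)$ and is normalized by $\pi_i(G)$. Moreover $\gamma\cdot\theta(a)=\theta(\pi_i(\gamma)a\pi_i(\gamma)^{-1})$.
\item The idempotent $p=\theta^{-1}(P)$ is a spectral projection of $\pi_i(\gamma_0)$. The logarithms of the moduli of the eigenvalues on $pV$ and on $\ker p$ are the Lyapunov exponents of $f$ on $E$ and on $F$, respectively, over $M_i$.
\item Let $Z$ be the centralizer of $A$ in $\GL(V)$. The sets
\[\Fr_x=\{\text{frames }b\text{ at }x:\ \theta(a)(x)=bab^{-1}\text{ for all }a\in A\}\]
form a continuous principal $Z$-bundle over $M$, and $\sigma(x)\in\Fr_x$ almost everywhere. If $b\in\Fr_x$, then $D_x\gamma\,b\,\pi(\gamma)^{-1}\in\Fr_{\gamma x}$.
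\end{enumerate}
The bundle $\Fr$ is smooth if and only if all sections in $\mathcal A$ are smooth.
\end{prop}

\begin{proof}
Fix $i$, and let $V_t$ be the sum of the generalized eigenspaces of $\pi_i(\gamma_0)$ for the eigenvalues of modulus $e^t$. Almost every $x\in M_i$ returns infinitely often, in both time directions, to a set on which $\sigma^{\pm1}$ is bounded. By \eqref{eq:CSR}, $\sigma(x)V_t$ is therefore the Oseledets space of $f$ with exponent $t$.

Domination makes every exponent on $E_x$ smaller than every exponent on $F_x$. Hence $\sigma(x)^{-1}P(x)\sigma(x)$ is almost everywhere equal to the spectral projection $p_i$ for the $\dim E$ eigenvalues of smallest modulus. In particular $\pi_i$ is nontrivial, so it is irreducible if $d=d(G)$.

The projection $p_i$ is a polynomial in $\pi_i(\gamma_0)$, so it commutes with $\KK_i$. Then \eqref{eq:CSR} gives
\[\sigma^{-1}(\gamma\cdot P)\sigma=\pi_i(\gamma)p_i\pi_i(\gamma)^{-1}\qquad\text{almost everywhere on }M_i.\]
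Thus for every $S\in\mathcal A$ the function $\sigma^{-1}S\sigma$ has an almost constant value $\phi_i(S)$ on $M_i$. The maps $\phi_i$ are equivariant algebra homomorphisms. Their kernels intersect trivially, because $\mu$ has full support. So $\mathcal A$ is finite dimensional.

The algebra $\phi_i(\mathcal A)$ lies in the span of $\pi_i(G)$. It is normalized by $\pi_i(\Gamma)$, hence by $\pi_i(G)$, and so it is semisimple by Lemma \ref{lem:alg}(1). Every $\phi_i$ therefore kills the radical of $\mathcal A$, and $\mathcal A$ is semisimple.

Each $T_xM$ is an $\mathcal A$-module. Its isomorphism class is determined by the ranks at $x$ of the central idempotents of $\mathcal A$. These ranks are continuous in $x$, hence constant. So all the modules $T_xM$ are isomorphic, and they are isomorphic to every $(V,\phi_i)$. After conjugation all $\phi_i$ coincide, and they are injective. Let $A$ be their image and $\theta$ their inverse. This gives (1) and (2).

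In a chart, $x\mapsto\theta(\cdot)(x)$ takes values in a single $\GL(V)$-orbit in $\Hom(A,\End(V))$. An orbit of a real algebraic action is an embedded submanifold, here diffeomorphic to $\GL(V)/Z$. This gives the bundle $\Fr$ and the last sentence. The equivariance in (3) follows from (1).
\end{proof}

\begin{lem}\label{lem:ess}
In all three cases $p$ is essential. In cases \textbf{I} and \textbf{P}, the algebra $A$ is the span of $\pi(G)$, all $\pi_i$ equal $\pi$, and we may assume that $\kappa$ takes values in one maximal compact subgroup $\KK$ of $Z$.
\end{lem}

\begin{proof}
Let $W$ be an irreducible submodule for $\pi_i$, so that $\det\pi_i(\gamma_0)|_W=1$. In cases \textbf{A} and \textbf{P} the eigenvalues on $pV$ have modulus less than $1$, so $p|_W\neq I$. In case \textbf{A} the same argument for $\ker p$ gives $p|_W\ne0$.

In case \textbf{P}, if $p|_W=0$, then all the spaces $\pi_i(\gamma)pV$ lie in an invariant complement of $W$. A frame in $\Fr_x$ maps these spaces to the $(\gamma E)_x$, so this contradicts the spanning condition.

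In case \textbf{I}, $p$ is clearly essential for $\pi$. By Lemma \ref{lem:alg}(3), $A$ acts irreducibly on $V$. So every $\pi_i$ is irreducible, and $p$ is essential for each of them.

In cases \textbf{I} and \textbf{P} we now have $\pi_i(G)\subset A$ for all $i$. By Proposition \ref{prop:cont}(1) and Borel density, $g\mapsto\pi_i(g)\pi(g)^{-1}$ takes values in the center of $A$. It is thus a homomorphism to an abelian group, so it is trivial. Finally, each $\KK_i$ is conjugate in $Z$ to a subgroup of $\KK$.
\end{proof}

\subsection{Smoothness of non-expanded bundles}\label{sec:smooth}

\begin{prop}\label{prop:smooth}
Let $q\in A$ be an essential idempotent and $E'=\im\theta(q)$. Suppose that $E'\oplus\ker\theta(q)$ is a dominated splitting for an element of the action, and that $E'$ is non-expanded by that element. Then $E'$ is smooth.
\end{prop}

\begin{proof}
Put $U=qV$. For all $b\in\Fr_x$ and $\gamma\in\Gamma$ we have $(\gamma E')_x=b\pi(\gamma)U$. Let
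\begin{equation}\label{eq:s}
\mathfrak s=\{a\in\End(V):\ a\,\pi(g)U\subset\pi(g)U\text{ for all }g\in G\}.
\end{equation}
Let $\xi\in V^*$ be nonzero and let $a\in\End(V)\setminus\mathfrak s$. Each of the two conditions
\begin{equation}\label{eq:generic}
\xi|_{\pi(g)U}\ne0,\qquad a\,\pi(g)U\not\subset\pi(g)U
\end{equation}
defines a nonempty Zariski open set of $g\in G$. For the first, this is because $q$ is essential. So both hold for some $g\in\Gamma$.

For fixed $g$, the conditions are open in the compact space $\mathbb P(V^*)\times\mathbb P(\End(V)/\mathfrak s)$. Hence there are $\delta_1=e,\delta_2,\dots,\delta_m\in\Gamma$ such that every pair $(\xi,a)$ satisfies \eqref{eq:generic} for some $g=\delta_j$.

In a chart of $M$, consider the H\"older map $u(x)=((\delta_jE')_x)_{j\le m}$ to a product of Grassmannians. Its values lie in the $\GL(V)$-orbit $Y$ of $(\pi(\delta_j)U)_j$, which is an embedded submanifold. We use graph coordinates on the Grassmannians and check the hypotheses of Lemma \ref{lem:ell}.

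For (a), apply Lemma \ref{lem:plaque} to $\delta_jE'$ and the conjugate diffeomorphism. Take $c(t)=c_x(tv)$, and let $w(t)$ be the coordinate of $\im D_{tv}c_x$.

For (b), identify $T_xM$ with $V$ by a frame in $\Fr_x$. A nonzero tangent vector to $Y$ at $u(x)$ is induced by some $a\notin\mathfrak s$. Its $j$-th component vanishes exactly when $a$ preserves $\pi(\delta_j)U$. So (b) is \eqref{eq:generic}.

Thus $u$ is smooth, and its first component is $E'$.
\end{proof}

\subsection{Smoothness of $\Fr$}\label{sec:cases}

\subsubsection{Case \textbf{A}}
Apply Proposition \ref{prop:smooth} to $p$ and $f$, and then to $I-p$ and $f^{-1}$. Both $E$ and $F$ are smooth. Hence $P$ is smooth, and so are $\mathcal A$ and $\Fr$.

\subsubsection{Case \textbf{I}}
The commutant of $\pi(G)$ is $\R$, $\C$ or $\mathbb H$, so $Z=\R_{>0}\cdot\KK$. The frames of unit volume in $\Fr$ therefore form a compact set $\Fr^1$. By Proposition \ref{prop:cont}(3), for $b\in\Fr^1_x$ there is $b'\in\Fr^1_{\gamma x}$ with
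\begin{equation}\label{eq:conf}
D_x\gamma=|\det D_x\gamma|^{1/d}\ b'\,\pi(\gamma)\,b^{-1}.
\end{equation}
Let $e^t$ be the smallest modulus of an eigenvalue of $\pi(\gamma_0)$, let $q\in A$ be the corresponding spectral projection, and put $E'=\im\theta(q)$. By \eqref{eq:conf}, the splitting $E'\oplus\ker\theta(q)$ is dominated for $f$.

We claim that $E'$ is non-expanded. By \eqref{eq:conf}, its uniform growth rate is the maximum of $t+\frac1d\int\log|\det Df|\,d\nu$ over the ergodic $f$-invariant measures $\nu$. This number is the smallest Lyapunov exponent of $\nu$. If it were positive, the Pesin unstable manifold of a $\nu$-typical point would be an open set whose points are all backward asymptotic to each other. Since $\mu$ has full support, this contradicts Poincar\'e recurrence for $f\times f$ and $\mu\times\mu$. The claim follows, and $E'$ is smooth by Proposition \ref{prop:smooth}.

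The algebra $\mathfrak s$ of \eqref{eq:s} contains the commutant of $\pi(G)$. It is normalized by $\pi(G)$ and does not contain $\pi(G)$. By Lemma \ref{lem:alg}(2), $\mathfrak s^\times=Z$. With $U$ and $\delta_j$ as in the proof of Proposition \ref{prop:smooth}, the stabilizer of $(\pi(\delta_j)U)_j$ is thus $Z$. So $\Fr_x$ is exactly the set of frames sending this tuple to $u(x)$. Since $u$ is smooth, so is $\Fr$.

\begin{rmk}
Proposition \ref{prop:cont}, Lemma \ref{lem:ess} and \eqref{eq:conf} use only that the action is $C^1$. If it preserves a volume, \eqref{eq:conf} shows that $\alpha(\gamma)$ is Anosov whenever $\pi(\gamma)$ is hyperbolic. This is the dynamical conclusion of the main theorem of \cite{Lee}, here for every absolutely simple $G$ and every irreducible $\pi$.
\end{rmk}

\subsubsection{Case \textbf{P}}\label{sec:caseP}
Proposition \ref{prop:smooth} shows that $E$ is smooth. It does not apply to $F$, whose rates are unknown. We first prove that $\sigma$ is bounded, by a form of the Hopf argument.

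Fix $\delta\in\Gamma$ and put $\gamma=\delta\gamma_0\delta^{-1}$. Let $X$ be a smooth section of $\delta E$, let $\varphi$ be its time one map, and let $\ell_x$ be the flow line from $x$ to $\varphi x$. Suppose that $\mathcal E$ is $TM$ or $\delta F$, and that $\mathcal E$ carries a $\gamma$-invariant parallel transport $\Pi$ along paths tangent to $\delta E$. Suppose also that $\Pi$ tends uniformly to the identity as the length of the path tends to $0$. On the corresponding space $V$ or $V'=\pi(\delta)\ker p$, define
\[Q_n(x)=\sigma(\gamma^n\varphi x)^{-1}\,\Pi_{\gamma^n\ell_x}\,\sigma(\gamma^nx).\]

\begin{lem}\label{lem:hopf}
We have $\pi(\gamma)^nQ_0(x)\pi(\gamma)^{-n}\in\KK\,Q_n(x)\,\KK$. Along a subsequence, $Q_n(x)\to I$ for almost every $x$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:CSR} and the invariance of $\Pi$. For the second, take a compact set of measure at least $1-\epsilon$ on which $\sigma$ is continuous. The element $\gamma$ preserves the volume $\mu$, and $\varphi$ has bounded Jacobian. So $\gamma^nx$ and $\gamma^n\varphi x$ both lie in this set for all $x$ outside a set of measure $C\epsilon$. The length of $\gamma^n\ell_x$ tends to $0$ uniformly. Hence $Q_n\to I$ in measure.
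\end{proof}

\begin{lem}\label{lem:bdd}
The frame field $\sigma$ can be chosen with $\sigma$ and $\sigma^{-1}$ essentially bounded.
\end{lem}

\begin{proof}
The function $|\det\sigma|$, computed with the invariant volume, is $\Gamma$-invariant. Rescaling $\sigma$ by a power of it, we may assume $|\det\sigma|=1$. It is then enough to bound $\|\sigma\|$.

The Frobenius tensor $\bigwedge^2E\to TM/E$ is $f$-invariant. Its norm at $x$ is thus at most $C\|(D_xf^n|_F)^{-1}\|\,\|D_xf^n|_E\|^2$, which tends to $0$. So $\delta E$ is tangent to a smooth foliation. We apply Lemma \ref{lem:hopf} to the linear holonomy $\Pi$ of this foliation on $TM/\delta E\simeq\delta F$. We look at its diagonal blocks; a similar device is used in \cite{LM}.

Decompose $V'=\bigoplus V_t$ by the moduli $e^t$ of the eigenvalues of $\pi(\gamma)$. Let $p_t\in A$ be the spectral projections, and put $Q_{n,t}=p_tQ_n|_{V_t}$. On $V_t$ write $\pi(\gamma)=e^tow$, where $o$ is elliptic, $w$ is unipotent, and both commute with each other and with $\KK$. Let $\KK_t$ be the closure of the group generated by $o$ and $\KK|_{V_t}$, which is compact. Then
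\[w^nQ_{0,t}(x)w^{-n}\in\KK_t\,Q_{n,t}(x)\,\KK_t.\]
The left side is a polynomial in $n$ that is bounded along a subsequence, so it is constant. Passing to the limit gives $Q_{0,t}(x)\in\KK_t$ almost everywhere. Since
\[\sigma(\varphi x)\,Q_{0,t}(x)=\theta(p_t)(\varphi x)\,\Pi_{\ell_x}\,\sigma(x)|_{V_t},\]
we get $\|\sigma(\varphi x)|_{V'}\|\le C\|\sigma(x)|_{V'}\|$.

We have $AV'=V$ because $I-p$ is essential, and $\sigma(x)a=\theta(a)(x)\sigma(x)$ for $a\in A$. So $\|\sigma\|$ is uniformly comparable to $\|\sigma|_{V'}\|$. Applying the above to $sX$, we find a constant $C$ such that the flow $\varphi_s$ of $X$ satisfies, for each $|s|\le1$,
\[\|\sigma(\varphi_sx)\|\le C\|\sigma(x)\|\qquad\text{for almost every }x.\]

Given $x_0$, choose sections $X_1,\dots,X_d$ of translates of $E$ that form a basis at $x_0$, with flows $\varphi^1,\dots,\varphi^d$. By Fubini's theorem, for almost every $x$ we have
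\[\|\sigma(\varphi^1_{s_1}\cdots\varphi^d_{s_d}x)\|\le C^d\|\sigma(x)\|\qquad\text{for almost every }s\in[-1,1]^d.\]
If $x$ is close to $x_0$, the map $s\mapsto\varphi^1_{s_1}\cdots\varphi^d_{s_d}x$ is a diffeomorphism from a neighborhood of $0$ onto a neighborhood of $x_0$. So $\sigma$ is essentially bounded near $x_0$, and compactness finishes the proof.
\end{proof}

By \eqref{eq:CSR}, Lemma \ref{lem:bdd} and continuity,
\[\|D_x\gamma\,\theta(a)(x)\|\le C\|\pi(\gamma)a\|\qquad\text{for all }x\in M,\ \gamma\in\Gamma,\ a\in A.\]
Let $q\in A$ be the spectral projection of $\pi(\gamma_0)$ for the moduli less than $1$. Then $Df^n$ decays exponentially on $\im\theta(q)$, and $Df^{-n}$ grows at most polynomially on $\ker\theta(q)$. In particular this splitting is dominated.

On each irreducible submodule, $\pi(\gamma_0)$ has determinant one and, since $p$ is essential, eigenvalues of two different moduli. So $q$ is essential. Proposition \ref{prop:smooth} now applies to $q$ and to $I-q$, and $\theta(q)$ is smooth. By Borel density and Lemma \ref{lem:alg}(3), the $\pi(\Gamma)$-conjugates of $q$ generate $A$. Hence $\mathcal A$ and $\Fr$ are smooth.

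\subsection{The connection}\label{sec:conn}
We use the classical normalization of the torsion of a reduction of the frame bundle.

\begin{prop}\label{prop:conn}
In all three cases there is a smooth $\Gamma$-invariant affine connection $\nabla$ whose parallel transport preserves $\Fr$.
\end{prop}

\begin{proof}
Let $\z$ be the Lie algebra of $Z$. Read in frames of $\Fr$, two connections on $\Fr$ differ by an element of $V^*\otimes\z$. Their torsions differ by its image under the antisymmetrization
\[\partial\colon V^*\otimes\z\to\textstyle\bigwedge^2V^*\otimes V.\]
By Lemma \ref{lem:alg}(4), $\partial$ is injective. The group $A^\times\times Z$ is reductive, so $\im\partial$ has a complement $\mathcal C$ invariant under it. Hence $\Fr$ has exactly one connection $\nabla$ whose torsion lies in $\mathcal C$ in every frame, and this connection is smooth.

A connection preserves $\Fr$ exactly when all sections in $\mathcal A$ are parallel. Since $\mathcal A$ is $\Gamma$-invariant, $\gamma_*\nabla$ also preserves $\Fr$. Its torsion in the frame $D_x\gamma\,b\,\pi(\gamma)^{-1}$ is obtained by applying $\pi(\gamma)$ to the torsion of $\nabla$ in $b$. By Lemma \ref{lem:alg}(1), $\pi(\gamma)\mathcal C=\mathcal C$. Uniqueness gives $\gamma_*\nabla=\nabla$.
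\end{proof}

\section{Global rigidity}\label{sec:rig}

It remains to produce the affine models. An affine diffeomorphism of a double coset manifold multiplies the Haar volume by a constant, which must be $1$. So the invariant volume will follow.

\subsection{Case \textbf{A}}
Since $\mu$ has full support, every point is nonwandering for $f$. By the spectral decomposition, $f$ is transitive. Its stable and unstable bundles are smooth and it preserves $\nabla$. By Theorem \ref{thm:BL}, after a smooth conjugacy $M$ is an infranilmanifold covered by a simply connected nilpotent group $N$, and $f$ lifts to $x\mapsto b\,\Phi(x)$. The automorphism $\Phi$ is hyperbolic; write $\n=\n^s\oplus\n^u$ for its splitting of the Lie algebra. The deck transformations that are left translations form a lattice $\Lambda$ in $N$. It is the maximal nilpotent normal subgroup of $\pi_1(M)$, so it is characteristic. We must show that the other elements of $\Gamma$ are affine too.

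First we show that the lift of $\nabla$ is left invariant. Let $\nabla^0$ be the connection for which left invariant fields are parallel. In a left invariant frame, $\nabla-\nabla^0$ is a continuous function $S$ on the compact space $\Lambda\backslash N$. It satisfies $S(b\,\Phi(x))=\Phi_*S(x)$, where $\Phi_*$ is the linear map induced on tensors. So $S$ takes values in the space of tensors with bounded two-sided $\Phi_*$-orbit, on which the powers of $\Phi_*$ are uniformly bounded. By uniform continuity, $S$ takes the same value at any two forward or backward asymptotic points. Thus $S(x\exp X)=S(x)$ for $X\in\n^s\cup\n^u$, and $S$ is constant.

Let $L$ be the Lie group of $\nabla$-affine transformations of $N$ \cite[Chapter VI, \S1]{KN}, with Lie algebra $\mathfrak l$. It contains the left translations, so $\n\subset\mathfrak l$. It also contains $\Phi$ and all lifts of the maps $\alpha(\gamma)$. For $X\in\n^s\cup\n^u$, the conjugates of $\ad X$ by the powers of $\Ad\Phi$ accumulate at $0$, so $\ad X$ is nilpotent on $\mathfrak l$. By Lie's theorem the eigenvalues of $\ad X$ are linear functions of $X\in\n$. Hence $\ad X$ is nilpotent for every $X\in\n$.

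Let $\psi$ be a lift of some $\alpha(\gamma)$. It normalizes $\Lambda$. So for $X\in\log\Lambda$ there is $X'\in\n$ with $\exp(\Ad(\psi)X)=\exp X'$. Both $\ad(\Ad(\psi)X)$ and $\ad X'$ are nilpotent and they have the same exponential, so they are equal. Thus $Y=\Ad(\psi)X-X'$ is central in $\mathfrak l$, and $\exp Y=e$.

The flow $\exp tY$ commutes with the left translations. It is therefore right translation by a one-parameter subgroup of $N$, and this subgroup is periodic. Hence $Y=0$. Since $\log\Lambda$ spans $\n$, the map $\psi$ normalizes $N$, which means that it is affine. This proves Theorem \ref{thm:main} in case \textbf{A}.

\subsection{Cases \textbf{I} and \textbf{P}}
Here $Z$ is the centralizer of $\pi(G)$, and $V^G=0$.

\begin{lem}\label{lem:tensor}
A smooth $\Gamma$-invariant tensor field $\tau$ is fixed by $\pi(G)$ in every frame of $\Fr$, and it is parallel.
\end{lem}

\begin{proof}
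Let $\mathcal T$ be the tensor space over $V$ of the type of $\tau$, and let $t(x)\in\mathcal T$ be $\tau$ read in the frame $\sigma(x)$. Then $t(\gamma x)=\pi(\gamma)\kappa(\gamma,x)t(x)$. By recurrence, for almost every $x$ and every $\gamma$, the sequence $\pi(\gamma)^nt(x)$ has bounded subsequences as $n\to+\infty$ and as $n\to-\infty$. So $t(x)$ is fixed by the hyperbolic Jordan component of $\gamma$.

The hyperbolic component of $\gamma_0$ is $\exp X_0$ with $X_0\neq0$, by Proposition \ref{prop:cont}(2). The vectors $\Ad(\delta)X_0$, $\delta\in\Gamma$, span the simple algebra $\g$. Hence $t(x)\in\mathcal T^G$. The space $\mathcal T^G$ is $Z$-invariant and $\mu$ has full support, so the first assertion follows.

It follows that $\nabla\tau$ takes values in $V^*\otimes\mathcal T^G$. The tensor $\nabla\tau$ is also $\Gamma$-invariant, so its values are $G$-fixed. They lie in $(V^*)^G\otimes\mathcal T^G=0$.
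\end{proof}

In particular, the torsion $T$ and the curvature $R$ of $\nabla$ are parallel.

\begin{lem}\label{lem:metric}
There is a parallel Riemannian metric on $M$.
\end{lem}

\begin{proof}
Fix a $\KK$-invariant inner product on $V$.

\emph{Case} \textbf{P}. Let $h$ be the image of this inner product under $\sigma$. It is a bounded measurable metric. Apply Lemma \ref{lem:hopf} to the parallel transport of $\nabla$. Now $Q_0(x)$ lies in $Z$, so it commutes with $\pi(\gamma)$, and the lemma gives $Q_0(x)\in\KK$ almost everywhere. So for any smooth section $X$ of a translate of $E$, and for each time, transport along the flow of $X$ preserves $h$ almost everywhere. Hence $\nabla_Xh=0$ in the sense of distributions. These fields $X$ span $TM$, so $\nabla h=0$. Thus $h$ agrees almost everywhere with a smooth parallel metric.

\emph{Case} \textbf{I}. Since $Z=\R_{>0}\cdot\KK$, the bundle $\Fr$ defines a conformal structure that is preserved by parallel transport. If $T$ or $R$ is nonzero, exactly one metric in the conformal class gives that tensor norm $1$, and this metric is parallel.

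If $T=R=0$, we apply Theorem \ref{thm:Fried} and exclude its second alternative. As $d\ge3$, that alternative identifies the universal cover with $\R^d\setminus\{0\}$. The deck transformations and the lifts of the action are then affine maps preserving this set, so they are linear. The radial vector field descends to a nonzero $\Gamma$-invariant vector field on $M$. This contradicts Lemma \ref{lem:tensor}, because $V^G=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
The connection $\nabla$ preserves a metric on a compact manifold, so it is complete. Let $H$ be the group of $\nabla$-affine transformations of the universal cover $\widetilde M$ that preserve the lifts of all parallel tensor fields of $M$. It is a closed group of isometries, and it contains the deck group $\Lambda$. The transformations given by Theorem \ref{thm:KN} belong to $H$, so $H$ is transitive. Hence $M=\Lambda\backslash H/K$, where the stabilizer $K$ of a point $o$ is compact.

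Each $\alpha(\gamma)$ permutes the parallel tensor fields of $M$, so each lift $\psi$ normalizes $H$. Choose $b\in H$ with $bo=\psi(o)$, and put $\Phi(h)=b^{-1}\psi h\psi^{-1}b$. Then $\Phi(K)=K$ and $\psi(hK)=b\,\Phi(h)K$. So the action is affine.

Finally, suppose that $\pi$ is absolutely irreducible and not the adjoint representation. Then $Z=\R^\times$, and by Lemma \ref{lem:metric} the holonomy group lies in $\{\pm I\}$. Thus $R=0$. By the first Bianchi identity and Lemma \ref{lem:tensor}, $T$ is a $G$-invariant Lie bracket on $V$. By irreducibility, this Lie algebra is abelian or semisimple.

If it were semisimple, its derivations would be inner, and $\pi(\g)$ would be a nonzero submodule of $\ad V\simeq V$. Then $V$ would be the adjoint module. So $T=0$, and $M$ is a flat Riemannian manifold. An isometry of $\R^d$ with linear part $-I$ has a fixed point. So all deck transformations are translations, and $M$ is a torus whose flat connection is $\Gamma$-invariant.
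\end{proof}

\begin{proof}[Proof of Corollaries \ref{coro:main} and \ref{intro:coro}]
The groups in Corollary \ref{coro:main} are split and absolutely simple, and $\dim M=d(G)<\dim G$. So we are in case \textbf{I}, with a representation that is absolutely irreducible and not adjoint. The three parts of Corollary \ref{intro:coro} follow from case \textbf{A}, from Corollary \ref{coro:main}, and from case \textbf{P} with $E=E^s$ and $F=E^c\oplus E^u$.
\end{proof}

\end{document}
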